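\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,array}
\usepackage[colorlinks,citecolor=red,linkcolor=red]{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\comp}{{\mathrm{comp}}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{\bf Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{\bf Remark}
\newtheorem*{example*}{\bf Example}

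\begin{document}

\title[Unbounded solutions of the Benjamin--Ono equation]{Unbounded solutions of the Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Benjamin--Ono equation on the line is globally well-posed for smooth data that may oscillate and grow like $\abs{x}^\alpha$ with any $\alpha<1$. This range of $\alpha$ is optimal. The result applies almost surely to smooth stationary random data.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec.a}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Foreword}
An integral Hankel operator with a slowly decaying kernel need not map a test function into $L^2$. Pushnitski and Treil \cite{PT}, building on an observation of Berg and Szwarc \cite{BS}, overcame this by working with functions of zero average or, dually, with the derivative of the image. Here we apply their idea to a question that is not considered in \cite{BS,PT}: the Cauchy problem for the Benjamin--Ono equation with data that grow at infinity.

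\subsection{The equation: decaying and periodic data}
The Benjamin--Ono equation for a real-valued function $u(t,x)$ is
\begin{equation}
\partial_t u=\partial_x(\abs{D}u-u^2),\qquad u(0)=u_0,
\label{BO}
\end{equation}
where $D=-i\partial_x$ and
\begin{equation}
\abs{D}u(x)=\frac1\pi\int_0^\infty\frac{2u(x)-u(x+r)-u(x-r)}{r^2}\,\dd r.
\label{a1}
\end{equation}
The following classical theorem is the only fact about \eqref{BO} that we use without proof.

\begin{theorem}\cite{ABFS}\label{thm.a1}
If $u_0$ is real and belongs to $H^m(\bbR)$ for all $m$, then \eqref{BO} has a solution that belongs to $C^1(\bbR;H^m(\bbR))$ for all $m$.
\end{theorem}

Global well-posedness is now known in $H^s$ for all $s>-1/2$, both on the circle \cite{GKT} and on the line \cite{KLV}.

\subsection{The Lax operator and the explicit formula}
We write $\jap{f,g}=\int f\overline g\,\dd x$ and $\norm{f}$ for the inner product and the norm in $L^2=L^2(\bbR)$, and $\widehat f(\xi)=\int e^{-ix\xi}f(x)\dd x$. Let $L^2_\pm$ be the subspaces of functions with $\widehat f$ supported in $\pm\xi\geq0$, and let $\Pi_\pm$ be the projections onto them. The Lax operator of \eqref{BO}, which goes back to \cite{BK,Na}, acts in $L^2_+$ by
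\[
L_uf=Df-\Pi_+(uf).
\]
Let $G$ be the adjoint of multiplication by $x$ in $L^2_+$.

\begin{theorem}\cite{Ge}\label{thm.a2}
For real $u_0\in H^2(\bbR)$, the solution of \eqref{BO} satisfies
\[
\Pi_+u(t,z)=\frac1{2\pi i}\widehat f(0_+),\qquad f=(G-2tL_{u_0}-z)^{-1}\Pi_+u_0,\qquad \Im z>0.
\]
\end{theorem}

See \cite{GGM} for a survey of the applications of this formula of G\'erard. It does not extend as it stands to growing data. Indeed, a typical function in the domain of $G$ decays only like $1/x$, so its product with $u_0$ need not be in $L^2$. Also, $L_{u_0}$ is in general no longer semi-bounded.

\subsection{Non-decaying data}
Bounded perturbations of special backgrounds (bore-like, periodic, or with a square integrable derivative) were studied in \cite{ILS,Ga,Jo}. For general bounded and sufficiently smooth data, Zhao \cite{Zh} proved local well-posedness. Quasi-periodic data are treated in \cite{AA,Pa,Sc,Wa}, again on finite time intervals. Aitzhan and Ambrose \cite{AA} point out the obstacle to going further: the conservation laws no longer control the relevant norms.

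Much less is known when $u_0$ is unbounded. Fonseca and Linares \cite{FL} considered such data, in the tradition of Menikoff's work \cite{Me} on the KdV equation. As far as we know, results of this type require some derivative of $u_0$ to decay at infinity. This excludes data such as $(1+x^2)^{1/10}\cos x$. It also excludes the sample paths of a stationary Gaussian process with decaying correlations, which is the standard model of a random wave field. (For KdV, the flow for white noise on the line was constructed in \cite{KMV}.)

We are not aware of even a local existence theorem for \eqref{BO} with such data. The existence time given by the energy method tends to zero as the size of the data grows. Uniqueness is also a problem. On $\abs{x}<R$, Gronwall's inequality costs the factor $\exp(\abs{t}\sup_{\abs{x}<R}\abs{\partial_xu})$, while the kernel in \eqref{a1} damps the influence of $\abs{x}>R$ only by a power of $R$. We are thus led to three questions:
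\begin{itemize}
\item For which rates of growth of $u_0$ does \eqref{BO} have a global solution?
\item Is this solution unique?
\item Does it keep the rate of growth of $u_0$?
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}\label{sec.b}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We answer these questions for smooth data in the scale of power growth.

\subsection{The classes $\calO_\alpha$}\label{sec.b1}
Equation \eqref{BO} is invariant under the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$. This suggests allowing the frequency of $u$ to grow at the same rate as its amplitude.

\begin{definition*}
For $\alpha\geq0$, let $\calO_\alpha$ be the Fr\'echet space of real functions $u\in C^\infty(\bbR)$ such that
\[
\sup_{x\in\bbR}\,(1+\abs{x})^{-\beta(j+1)}\abs{u^{(j)}(x)}<\infty
\quad\text{for all }\beta>\alpha\text{ and }j\geq0.
\]
A \emph{solution of class $\calO_\alpha$} on an interval $I$ is a function $u\in C(I;\calO_\alpha)$ that is differentiable in $t$ and satisfies \eqref{BO} at every point.
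\end{definition*}

For example, $\calO_\alpha$ contains $(1+x^2)^{\alpha/2}\cos x$, as well as the same function with $\cos x$ replaced by $\cos\bigl((1+x^2)^{(1+\alpha)/2}\bigr)$. We record three elementary facts for $\alpha<1$.
\begin{itemize}
\item Bounded subsets of $\calO_\alpha$ are relatively compact. On such sets, convergence in $\calO_\alpha$ is the same as convergence in $C^\infty(\bbR)$, i.e.\ locally uniform convergence of all derivatives.
\item Formula \eqref{a1} defines a continuous map from $\calO_\alpha$ to $C^\infty(\bbR)$. Hence every solution of class $\calO_\alpha$ belongs to $C^1(I;C^\infty(\bbR))$.
\item Fix a real $\chi\in C^\infty_\comp(-2,2)$ equal to $1$ on $[-1,1]$. Then $\chi(x/n)u\to u$ in $\calO_\alpha$ for each $u\in\calO_\alpha$.
\end{itemize}

\subsection{Global well-posedness}

\begin{theorem}\label{thm.b1}
Let $0\leq\alpha<1$.
\begin{enumerate}[\rm(i)]
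\item For every $u_0\in\calO_\alpha$, problem \eqref{BO} has a solution of class $\calO_\alpha$ on $\bbR$.
\item Two solutions of class $\calO_\alpha$ on an interval that agree at one time coincide.
\item The map $u_0\mapsto u$ is continuous from $\calO_\alpha$ to $C([-T,T];\calO_\alpha)$ for every $T>0$.
\end{enumerate}
\end{theorem}

No smallness or asymptotic behaviour of $u_0$ is assumed. Part (ii) concerns all solutions in the class, however they are constructed. The range of $\alpha$ cannot be enlarged:

\begin{example*}
The integrand in \eqref{a1} vanishes for linear functions. Thus $u(t,x)=x/(2t-2)$ is a solution of class $\calO_1$ on $[0,1)$, and it blows up at $t=1$. So (i) and (ii) cannot both hold for $\alpha=1$.
\end{example*}

\subsection{The growth of solutions}
Existence will follow from an a priori estimate, which is global in space and time.

\begin{theorem}\label{thm.b2}
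Let $0\leq\alpha<\beta<1$, let $j\geq0$, and let $\calB\subset\calO_\alpha$ be bounded. There is a constant $C$ such that every solution of class $\calO_\alpha$ with $u(0)\in\calB$ satisfies, on its interval of definition,
\[
\abs{\partial_x^ju(t,x)}\leq C\bigl(1+\abs{x}+\abs{t}^{1/(1-\beta)}\bigr)^{\beta(j+1)}.
\]
\end{theorem}

\begin{remark*}
If all derivatives of $u_0$ are bounded, we can take for $\calB$ the set of translates of $u_0$. This gives $\sup_x\abs{\partial_x^ju(t,x)}=O(\abs{t}^\eps)$ as $\abs{t}\to\infty$, for every $\eps>0$. The smoothness of the data is used in an essential way, and we make no claim about rough data or about the borderline growth $o(\abs{x})$.
\end{remark*}

\subsection{A substitute for the explicit formula}
For $0<\gamma<1$, let $\calD=\calD_\gamma$ be the set of smooth $f\in L^2_+$ such that $xf\in L^2$ and
\[
\abs{f^{(k)}(x)}\leq C_k(1+\abs{x})^{p+\gamma k}\quad\text{for some $p$ and all $k\geq0$.}
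\]
This set is dense in $L^2_+$. For $f\in\calD$, the function $\widehat f\in H^1(\bbR)$ vanishes on $(-\infty,0]$. Hence $xf\in L^2_+$, and $f$ has \emph{zero average}. We will see that $L_u$ is well-defined on $\calD$ for $u\in\calO_\alpha$, $\alpha<\gamma$.

\begin{theorem}\label{thm.b3}
Let $0\leq\alpha<\gamma<1$ and let $u$ be a solution of class $\calO_\alpha$ on $[0,t]$. There is a unitary operator $W$ in $L^2_+$ such that $W\calD=\calD$ and
\begin{equation}
WL_{u(t)}f=L_{u_0}Wf,\qquad W(xf)=(x-2tL_{u_0})Wf,\qquad f\in\calD.
\label{b1}
\end{equation}
\end{theorem}

For decaying solutions, relations of this kind are due to G\'erard; they underlie his proof of Theorem~\ref{thm.a2}.

\subsection{Stationary random data}
As an application, we construct the dynamics of random waves on the whole line and identify it as the limit of the dynamics on large circles.

\begin{theorem}\label{thm.b4}
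Let $u_0$ be a real stationary random function on $\bbR$ with smooth sample paths, such that $\bbE\abs{u_0^{(j)}(0)}^2<\infty$ for all $j$.
\begin{enumerate}[\rm(i)]
\item Almost surely $u_0\in\calO_{1/2}$. If $u_0$ is Gaussian, then almost surely $u_0\in\calO_0$. The solution $u(t)$ is stationary in $x$, and it is ergodic if $u_0$ is.
\item Let $u^n$ be the solution whose initial datum is $4n$-periodic and equals $\chi(x/n)u_0$ on $[-2n,2n]$. Almost surely, $u^n\to u$ locally uniformly in $(t,x)$, together with all $x$-derivatives.
\end{enumerate}
\end{theorem}

\subsection{Dictionary}
The table shows what we borrow from \cite{PT}. There $\Gamma_\mu$ is the Hankel operator whose kernel is the Laplace transform of a measure $\mu$, and $\dd\nu(x)=x\dd\mu(x)$.

\medskip
{\renewcommand{\arraystretch}{1.3}
\begin{center}
\begin{tabular}{|c|c|}
\hline
In \cite{PT} & In this paper\\
\hline
$\Gamma_\mu$ with a slowly decaying kernel & $f\mapsto\Pi_-(uf)$ with a growing symbol $u$\\
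test functions of zero average & $\calD$\\
$(\Gamma_\mu f)'=-\Gamma_\nu f$ & $K_uf=\partial_x\Pi_-(uf)$\\
splitting of $\mu$ & splitting of $u$ (Lemma~\ref{lma.c3})\\
approximation by shifts & approximation by $(1-ix/N)^{-1}f$\\
ODE for a deficiency vector & Lemma~\ref{lma.e1}\\
\hline
\end{tabular}
\end{center}}

\subsection{Main ideas of proof}
We use three observations.

\emph{Differentiating the Hankel operator.}
The operator $L_u$ differs from the differential operator $D-u$ by the Hankel operator $f\mapsto\Pi_-(uf)$. For growing $u$ the latter is not defined on all of $L^2_+$, but its derivative $K_u$ is. Moreover, $K_u$ is smoothing: whatever $f$ is, $K_uf$ oscillates no faster than $u$.

\emph{Removing the potential.}
The operator $D-u$ is conjugate to $D$ by $e^{i\theta}$, where $\theta'=u$. This is essentially Tao's gauge transform \cite{Ta}. It turns each linear problem that we meet into a free one, with a source term given by $K_u$. In this way an $L^2$ bound, which comes from unitarity, yields bounds on all derivatives.

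\emph{Testing at the right scale.}
These bounds lose a power of $\abs{x}$, but the power does not depend on the order of the derivative, so interpolation removes almost all of the loss. We apply this to the image under $W$ of a reproducing kernel concentrated at the local wavelength of $u$. The result controls $u(t)$ pointwise.

\subsection{The structure of the paper}
Section~\ref{sec.c} deals with the operator $K_u$. Theorem~\ref{thm.b3} is proved in Section~\ref{sec.d} and Theorem~\ref{thm.b2} in Section~\ref{sec.e}. Theorems~\ref{thm.b1} and \ref{thm.b4} are deduced in Section~\ref{sec.f}. The Appendix contains the proofs of two elementary lemmas.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hankel operators with growing symbols}\label{sec.c}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Definitions}
Fix $0<\gamma<1$. We consider families of functions of $x$ that depend on some parameters, one of which is a number $R\geq1$. All constants are understood to be independent of these parameters. Put
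\[
\rho(x)=R+\abs{x}.
\]

\begin{definition*}
A family of smooth functions $f$ is \emph{slow} if there are $p\geq0$ and $C_k$ such that
\[
\abs{f^{(k)}(x)}\leq C_k\rho(x)^{p+\gamma k}\quad\text{for all }k\geq0.
\]
A family of real smooth functions $u$ is \emph{admissible} if $\abs{u^{(j)}}\leq C_j\rho^{\gamma(j+1)}$ for all $j\geq0$.
\end{definition*}

It is important that $p$ does not depend on $k$. A single function is regarded as a family with $R=1$. Thus $\calD$ consists of the slow functions $f\in L^2_+$ with $xf\in L^2$, and bounded subsets of $\calO_\alpha$ are admissible if $\alpha<\gamma$. The following properties are immediate.
\begin{itemize}
\item Sums, products and derivatives of slow families are slow. The families $x$ and $R$ are slow.
\item If $u$ is admissible and $\theta$ is a real primitive of $u$, then $u$ and $e^{\pm i\theta}$ are slow.
\item Fix $\phi_0\in C^\infty_\comp(-1,1)$ with integral $1$. If $f$ is a family of distributions, $f'$ is slow and $\abs{\jap{f,\phi_0}}\leq CR^p$, then $f$ is slow.
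\end{itemize}
The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lma.c1}
If $f$ is slow and $\gamma<\sigma\leq1$, then $\norm{f'}\leq C\norm{\rho^\sigma f}+C$.
\end{lemma}

\begin{lemma}\label{lma.c2}
Let $H$ be a slow family.
\begin{enumerate}[\rm(i)]
\item Let $\Im z=R^{-\gamma}$ and let $\zeta$ be real with $\abs{\zeta}\leq2R^{1-\gamma}$. If $F\in L^2$ satisfies $(x-\overline z-\zeta D)F=H$ in the sense of distributions, then $F$ is slow.
\item If $R=1$ and $T>0$, then the family $e^{isD^2}H$, $\abs{s}\leq T$, is slow.
\end{enumerate}
\end{lemma}

\subsection{The derivative of a Hankel operator}
If $\phi$ is a Schwartz function, then the Fourier transform of $\phi'$ vanishes at the origin, and so
\begin{equation}
x\Pi_\pm\phi'=\Pi_\pm(x\phi')\in L^2.
\label{c1}
\end{equation}
Therefore, for $F\in\rho L^2$ we can define the distributions $\partial\Pi_\pm F$ by
\[
\jap{\partial\Pi_\pm F,\phi}=-\jap{F,\Pi_\pm\phi'}.
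\]
Their sum is $F'$, and for $F\in L^2$ they are the derivatives of $\Pi_\pm F$. By \eqref{c1},
\begin{equation}
\partial\Pi_+(xF)=(x\Pi_+F)',\qquad F\in L^2.
\label{c2}
\end{equation}
Away from the support of $F$ we have
\begin{equation}
\partial\Pi_-F(x)=-\frac1{2\pi i}\int\frac{F(x')}{(x-x')^2}\,\dd x'.
\label{c3}
\end{equation}
This is clear for $F\in L^2$ and extends to $F\in\rho L^2$ by continuity. For admissible $u$, we set
\[
K_uh=\partial\Pi_-(uh),\qquad h\in L^2_+.
\]

\begin{lemma}\label{lma.c3}
Let $u$ be admissible and let $h\in L^2_+$ with $\norm{h}\leq C$. Then $K_uh$ is slow.
\end{lemma}
\begin{proof}
Fix $x_0$, put $r=\rho(x_0)$ and write $u=u_1+u_2$ with $u_1=\chi(x/4r)u$. For $\abs{x}\leq2r$, formula \eqref{c3} and Cauchy--Schwarz give
\[
\abs{\partial_x^kK_{u_2}h(x)}\leq C_k\int_{\abs{x'}\geq4r}\abs{x'}^{\gamma-2-k}\abs{h(x')}\,\dd x'\leq C_k.
\]
For $\xi>0$, the Fourier transform of $\Pi_-(u_1h)$ at $-\xi$ is the Hankel integral
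\[
\frac1{2\pi}\int_0^\infty\widehat u_1(-\xi-\xi')\widehat h(\xi')\,\dd\xi'.
\]
Since $\xi\leq\xi+\xi'$, Young's inequality gives
\[
\norm{\partial_x^m\Pi_-(u_1h)}\leq C\norm{\xi^m\widehat u_1}_{L^1}\leq C\norm{u_1^{(m)}}_{H^1}\leq C_mr^{1/2+\gamma(m+2)}.
\]
Using this with $m=k+1$, $k+2$ and the Sobolev inequality, we get $\abs{\partial_x^kK_{u_1}h(x_0)}\leq C_kr^{5+\gamma k}$.
\end{proof}

\subsection{The operators $x$ and $L_u$ on $\calD$}
Let $u$ be admissible and let $h\in\calD$. Then $uh\in L^2$, and $h'\in L^2$ by Lemma~\ref{lma.c1}. So $L_uh\in L^2_+$ is well-defined, and $L_u$ is symmetric on $\calD$. We have
\begin{equation}
L_uh=Dh-uh+n,\qquad n=\Pi_-(uh),\qquad n'=K_uh.
\label{c4}
\end{equation}

\begin{lemma}\label{lma.c4}
\begin{enumerate}[\rm(i)]
\item Let $u$ be admissible and let $h\in\calD$ be a slow family with $\norm{\rho h}\leq CR$. Then $L_uh$ is slow.
\item Let $\Im z>0$. If $f\in L^2_+$ is a slow function, then $(x-\overline z)^{-1}f\in\calD$. The orthogonal complement of $(x-z)\calD$ in $L^2_+$ is spanned by $k_z=(x-\overline z)^{-1}$.
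\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\norm{h}\leq C$ and $\norm{n}\leq CR$. By Lemma~\ref{lma.c3}, $n'$ is slow, and hence so is $n$. It remains to use \eqref{c4}.

(ii) The first claim is clear. It shows that $(x-z)\calD$ contains a dense subset of $\frac{x-z}{x-\overline z}L^2_+$, which is the orthogonal complement of $k_z$. On the other hand, $\jap{(x-z)h,k_z}=\int h\,\dd x=0$ for $h\in\calD$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm.b3}}\label{sec.d}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $R=1$, the solution $u=u(s)$, $s\in[0,t]$, is fixed, and constants may depend on it. The family $u(s)$ is admissible. The operator $W$ will be the propagator of a linear equation. We first construct it as a weak limit, and then show that nothing is lost in the limit.

\subsection{Initial step in the proof}
For $f\in L^2_+$ we define the distribution
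\begin{align}
P_uf&=-if''-2\partial\Pi_+(uf)+(u'+i\abs{D}u)f
\label{d1}\\
&=-if''-2uf'-u'f+i(\abs{D}u)f+2K_uf.
\label{d2}
\end{align}
For decaying $u$, this is the second operator of the Lax pair, in the form used in \cite{KLV}. Put
\[
\theta(s,x)=\int_0^xu(s,x')\,\dd x'+\int_0^s(\abs{D}u-u^2)(s',0)\,\dd s'.
\]
By \eqref{BO}, we have $\partial_x\theta=u$ and $\partial_s\theta=\abs{D}u-u^2$. Differentiating $e^{-i\theta}f$ and using \eqref{d2}, we obtain, for $f=f(s)$,
\begin{equation}
(\partial_s-iD^2)(e^{-i\theta}f)=e^{-i\theta}\bigl(\partial_sf-P_uf+2K_uf\bigr).
\label{d3}
\end{equation}
Next, for $N\geq1$ let $w=w_N=(1-ix/N)^{-1}$. In the Fourier variable, multiplication by $w$ is an average of right shifts.

\begin{lemma}\label{lma.d1}
For every slow function $f\in L^2_+$,
\[
P_u(wf)-wP_uf=\frac{2i}{N}\,wL_u(wf).
\]
\end{lemma}
\begin{proof}
Put $g=wf\in\calD$. From $w'=iw^2/N$ we get $-ig''+iwf''=\frac{2i}{N}wDg$. Since $uf=(1-ix/N)ug$ and $ug\in L^2$, identity \eqref{c2} gives
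\[
w\,\partial\Pi_+(uf)=\partial\Pi_+(ug)-\frac iN\,w\,\Pi_+(ug).
\]
The last term in \eqref{d1} commutes with $w$. Adding up gives the claim.
\end{proof}

\subsection{Three conservation laws}
Note that a slow family that is continuous in $s$ as a distribution is continuous in $s$ with values in $C^\infty(\bbR)$.

\begin{lemma}\label{lma.d2}
Let $g(s)\in\calD$ and $r(s)\in L^2$ be slow families, continuous in $s$, such that $\norm{\rho g}+\norm{r}\leq C$ and $\partial_sg=P_ug+r$.
\begin{enumerate}[\rm(i)]
\item The function $\norm{g(s)}^2$ is absolutely continuous, with the derivative $2\Re\jap{r,g}$.
\item If $r=0$, then $\jap{L_ug,g}$ and $\jap{(x+2sL_u)g,g}$ do not depend on $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $F=e^{-i\theta}g$ and $n=\Pi_-(ug)$. By \eqref{d3} and \eqref{c4},
\[
\partial_sF=iD^2F+H,\qquad H=e^{-i\theta}(r+2n'),\qquad DF=e^{-i\theta}(L_ug-n).
\]
The families $F$ and $H$ are slow and continuous in $s$. The norms $\norm{n}$, $\norm{L_ug}$ and $\norm{DF}$ are bounded, by Lemma~\ref{lma.c1}. Also $\jap{DF,F}=\jap{L_ug,g}$, because $n\perp g$. For a real Schwartz function $a$, integration by parts gives
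\begin{align}
\frac{\dd}{\dd s}\jap{aF,F}&=-2\Re\jap{a'DF,F}+2\Re\jap{H,aF},
\label{d4}\\
\frac{\dd}{\dd s}\Re\jap{aDF,F}&=-2\jap{a'DF,DF}+\tfrac12\jap{a'''F,F}+2\Re\jap{H,aDF-\tfrac i2a'F}.
\label{d5}
\end{align}
Let $a_\eps(x)=a_1(\eps x)$, where $a_1$ is a real Schwartz function, $a_1(0)=1$ and $\widehat a_1$ is supported in $[-1,1]$. If $m\in L^2_+$ is slow, then the Fourier transforms of $a_\eps m$ and $a_\eps'm$ are supported in $[-\eps,\infty)$. As $n\in L^2_-$, only the frequencies in $[-\eps,0]$ contribute to their pairings with $n'$. Thus
\begin{equation}
\abs{\jap{n',a_\eps m}}+\abs{\jap{n',a_\eps'm}}\leq C\eps\norm{n}\norm{m},\qquad 0<\eps\leq1.
\label{d6}
\end{equation}
We now integrate \eqref{d4} and \eqref{d5} in $s$ and let $\eps\to0$.

Identity \eqref{d4} with $a=a_\eps$, together with \eqref{d6} for $m=g$, gives (i).

Let $r=0$. In \eqref{d5} with $a=a_\eps$, the first two terms on the right are $O(\eps)$. The last one equals
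\[
4\Re\jap{n',a_\eps L_ug-\tfrac i2a_\eps'g}+2\jap{a_\eps'n,n},
\]
which is $O(\eps)$ by \eqref{d6}. Hence $\jap{L_ug,g}$ is constant.

Finally, take $a=xa_\eps$ in \eqref{d4}. Then $a'\to1$ pointwise and boundedly, and $\jap{H,aF}=2\jap{n',a_\eps xg}=O(\eps)$ by \eqref{d6} with $m=xg$. So the derivative of $\jap{xg,g}$ is $-2\jap{L_ug,g}$. This proves (ii).
\end{proof}

\subsection{Construction of $W$}
\mbox{}

\emph{Step 1: a weak propagator.}
Let $u_n=\chi(x/n)u$. Since $u_n'+i\abs{D}u_n=2\Pi_+u_n'$, formula \eqref{d1} shows that $P_{u_n}$ maps $H^2\cap L^2_+$ into $L^2_+$. By \eqref{d2}, it is the compression to $L^2_+$ of $iD^2$ plus a skew-symmetric first order operator with bounded coefficients. So $iP_{u_n(s)}$ is self-adjoint on $H^2\cap L^2_+$, and on this domain it is strongly continuously differentiable in $s$. By Kato's theorem \cite{Ka}, under these two conditions the equation $\partial_sf=P_{u_n}f$ has a unitary propagator $W_n(s,s_0)$. For $f\in L^2_+$ and $\phi\in C^\infty_\comp(\bbR)$, we have
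\begin{equation}
\frac{\dd}{\dd s}\jap{W_n(s,s_0)f,\phi}=\jap{W_n(s,s_0)f,\ i\phi''+2u_n\Pi_+\phi'+(u_n'-i\abs{D}u_n)\phi}.
\label{d7}
\end{equation}
As $n\to\infty$, we have $u_n/\rho\to u/\rho$ uniformly and $\abs{D}u_n\to\abs{D}u$ locally uniformly. By \eqref{c1}, the second argument on the right of \eqref{d7} converges in $L^2$, uniformly in $s$.

By the Arzel\`a--Ascoli theorem, along a subsequence the operators $W_n(s,s_0)$ converge weakly, for all $s\in[0,t]$ and $s_0\in\{0,t\}$. The limits $W(s,s_0)$ are contractions in $L^2_+$, and $W(0,t)^*=W(t,0)$. The function $f(s)=W(s,s_0)f$ is weakly continuous and satisfies
\begin{equation}
\partial_sf=P_uf,\qquad f(s_0)=f,\qquad \norm{f(s)}\leq\norm{f},
\label{d8}
\end{equation}
where the equation holds in the sense of distributions. From now on, $f\in\calD$.

\emph{Step 2: regularity.}
By \eqref{d3}, the function $F=e^{-i\theta}f(s)$ solves
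\[
(\partial_s-iD^2)F=H,\qquad H=2e^{-i\theta}K_uf(s).
\]
Here $H$ is continuous in $s$, and it is slow by Lemma~\ref{lma.c3}. As $F$ is bounded in $L^2$, the equation holds in tempered distributions, and so
\[
F(s)=e^{i(s-s_0)D^2}F(s_0)+\int_{s_0}^se^{i(s-s')D^2}H(s')\,\dd s'.
\]
By Lemma~\ref{lma.c2}(ii), the family $F(s)$ is slow. Hence so is $f(s)$.

\emph{Step 3: decay.}
Put $g=w_Nf(s)\in\calD$. By Lemma~\ref{lma.d1}, we have $\partial_sg=P_ug-\frac{2i}{N}w_NL_ug$. For fixed $N$, Lemma~\ref{lma.d2}(i) applies, in view of Lemmas~\ref{lma.c1} and \ref{lma.c4}(i). Since $\jap{L_ug,g}$ is real and $w_N-1=ixw_N/N$, it gives
\[
N^2\Bigl|\frac{\dd}{\dd s}\norm{g}^2\Bigr|=4N\abs{\Im\jap{(w_N-1)L_ug,g}}\leq4\norm{L_ug}\norm{xg}.
\]
The family $g$ is slow uniformly in $N$ and $s$. So by Lemma~\ref{lma.c1}, $\norm{L_ug}\leq C(1+\norm{xg})$ with $C$ independent of $N$. Further, $x^2\abs{w_N}^2=N^2(1-\abs{w_N}^2)$, and therefore
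\[
\norm{xg(s)}^2=N^2\bigl(\norm{f(s)}^2-\norm{g(s)}^2\bigr).
\]
Combining this with the inequality in \eqref{d8}, we find
\[
\norm{xg(s)}^2\leq\norm{xg(s_0)}^2+C\Bigl|\int_{s_0}^s\bigl(1+\norm{xg(s')}^2\bigr)\dd s'\Bigr|.
\]
As $\norm{xg(s_0)}\leq\norm{xf}$, Gronwall's inequality bounds $\norm{xg(s)}$ uniformly in $N$ and $s$. Letting $N\to\infty$, we get $\norm{xf(s)}\leq C$. In particular, $f(s)\in\calD$.

\emph{Step 4: conclusion.}
We can now apply Lemma~\ref{lma.d2} to $f(s)$, with $r=0$. By part (i), both $W:=W(0,t)$ and $W^*=W(t,0)$ are isometric on the dense set $\calD$, and by Step 3 they map $\calD$ into itself. So $W$ is unitary and $W\calD=\calD$. By part (ii), for $f\in\calD$,
\[
\jap{L_{u_0}Wf,Wf}=\jap{L_{u(t)}f,f},\qquad \jap{(x-2tL_{u_0})Wf,Wf}=\jap{xf,f}.
\]
Polarisation gives \eqref{b1}. The proof of Theorem~\ref{thm.b3} is complete. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
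\section{Proof of Theorem~\ref{thm.b2}}\label{sec.e}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Equation \eqref{BO} is invariant under $u(t,x)\mapsto u(-t,-x)$, so we may assume that $t>0$. We fix exponents $\alpha<\gamma<\sigma<\beta$; the exponent $\sigma$ will be chosen close to $\gamma$ at the end. To estimate $u(t)$ at a point $y$, we put
\[
R=1+\abs{y}+t^{1/(1-\beta)},\qquad \eta=R^{-\gamma},\qquad z=y+i\eta,\qquad \zeta=2t.
\]
Then $\zeta\leq2R^{1-\sigma}\leq2R^{1-\gamma}$. The parameters of our families are now $t$, $y$ and the solution $u$. \emph{Constants may depend on $\calB$ and on the exponents, but not on these parameters.} The family $u_0$ is admissible; nothing quantitative is assumed about $u(t)$.

\subsection{Initial step: testing against derivatives}
The next lemma is modelled on \cite[Lemma~3.2]{PT}.

\begin{lemma}\label{lma.e1}
Let $h,f\in L^2_+$, where $\norm{h}\leq C$ and $f$ is slow. Suppose that
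\begin{equation}
\jap{h,(x-z-\zeta L_{u_0})\phi}=\jap{f,\phi}\quad\text{for all }\phi\in\calD.
\label{e1}
\end{equation}
Then $h$ is slow.
\end{lemma}
\begin{proof}
Consider the distribution
\[
H=(x-\overline z-\zeta D+\zeta u_0)h.
\]
In \eqref{e1}, take $\phi=\Pi_+\psi'$, where $\psi$ is a Schwartz function; by \eqref{c1}, $\phi\in\calD$. Using \eqref{c1} once more, we obtain
\[
\jap{H,\psi'}-\zeta\jap{u_0h,\Pi_-\psi'}=\jap{f,\psi'},
\quad\text{that is,}\quad
H'=f'+\zeta K_{u_0}h.
\]
By Lemma~\ref{lma.c3}, $H'$ is slow. Directly from the definition of $H$, we have $\abs{\jap{H,\phi_0}}\leq CR^2$. Hence $H$ is slow. If $\theta$ is a real primitive of $u_0$, then
\[
(x-\overline z-\zeta D)(e^{-i\theta}h)=e^{-i\theta}H,
\]
and Lemma~\ref{lma.c2}(i) completes the proof.
\end{proof}

\subsection{Iterating the Lax operator}
We define functions $e_k\in L^2_+$ and $d_k\in\calD$ by
\begin{equation}
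e_0=\frac{\eta^{1/2}}{x-\overline z},\qquad d_k=\frac{\eta\,e_k}{x-\overline z},\qquad e_{k+1}=\eta L_{u(t)}d_k.
\label{e2}
\end{equation}
This makes sense by Lemma~\ref{lma.c4}, applied for fixed values of the parameters. Note that $\norm{e_0}^2=\pi$ and $\norm{d_k}\leq\norm{e_k}$.

\begin{lemma}\label{lma.e2}
For every $k\geq0$, we have $\norm{e_k}\leq C_kR^{(\sigma-\gamma)k}$.
\end{lemma}
\begin{proof}
Let $W$ be as in Theorem~\ref{thm.b3}, and put
\[
f_k=R^{-(\sigma-\gamma)k}We_k,\qquad h_k=R^{-(\sigma-\gamma)k}Wd_k\in\calD.
\]
By \eqref{b1} and \eqref{e2},
\begin{equation}
(x-\overline z-\zeta L_{u_0})h_k=\eta f_k,\qquad f_{k+1}=R^{-\sigma}L_{u_0}h_k,\qquad \norm{h_k}\leq\norm{f_k}.
\label{e3}
\end{equation}
We prove by induction that $f_k$ is a slow family and $\norm{f_k}\leq C_k$.

For $\phi\in\calD$, by \eqref{b1} and Lemma~\ref{lma.c4}(ii),
\[
\jap{f_0,(x-z-\zeta L_{u_0})\phi}=\jap{e_0,(x-z)W^*\phi}=0.
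\]
So $f_0$ is slow by Lemma~\ref{lma.e1}.

Assume the claim for $f_k$, and write $h=h_k$. By \eqref{e3} and the symmetry of $x-\zeta L_{u_0}$ on $\calD$, relation \eqref{e1} holds with $f=\eta f_k$. Hence $h$ is slow. Lemma~\ref{lma.c1}, H\"older's inequality and the bound $\norm{h}\leq C$ give
\begin{equation}
\norm{L_{u_0}h}\leq\norm{h'}+\norm{u_0h}\leq C\norm{\rho^\sigma h}+C\leq C\norm{\rho h}^\sigma+C.
\label{e4}
\end{equation}
Since $\rho\leq2R+\abs{x-\overline z}$, the first equation in \eqref{e3} now yields
\[
\norm{\rho h}\leq CR+\zeta\norm{L_{u_0}h}\leq CR+CR^{1-\sigma}\norm{\rho h}^\sigma.
\]
The left hand side is finite and $\sigma<1$, so $\norm{\rho h}\leq CR$. Returning to \eqref{e4}, we get $\norm{f_{k+1}}\leq C$. By Lemma~\ref{lma.c4}(i), $f_{k+1}$ is slow. This completes the induction. As $W$ is unitary, the lemma follows.
\end{proof}

\subsection{Recovering the potential}
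The next lemma is a local regularity statement at unit scale.

\begin{lemma}\label{lma.e3}
Let $v$ be a real smooth function with $v/(1+\abs{x})\in L^\infty$. Put $\omega=(x+i)^{-1}$ and
\[
g_0=\omega,\qquad g_{k+1}=D(\omega g_k)-\Pi_+(v\omega g_k).
\]
Let $m\geq2$ and $A\geq1$. Suppose that $g_k\in L^2_+$ and $\norm{g_k}\leq A$ for $k\leq m$. Then
\[
\norm{v}_{H^{m-1}(-1,1)}\leq CA^p,
\]
where $C$ and $p$ depend only on $m$.
\end{lemma}
\begin{proof}
We say that a function is \emph{controlled in $H^s$} if its $H^s$ norm on each bounded interval is at most $CA^p$, with $C$ and $p$ depending only on $s$, $m$ and the interval.

\emph{Step 1: expressing $v$ through $g_1$.}
Put $q=\Pi_+(v\omega^2)=D(\omega^2)-g_1$ and $b=(x+i)/(x-i)$. Then $v/(1+x^2)=bv\omega^2$ is a real function in $L^2$, and $bL^2_-\subset L^2_-$. Therefore
\[
\frac{v}{1+x^2}=2\Re\Pi_+(bq)=2\Re\Bigl(bq-\frac{2iq(i)}{x-i}\Bigr).
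\]
Here $q(i)$ is the value of the analytic extension of $q$, and $\abs{q(i)}\leq\norm{q}\leq CA$. It follows that $\norm{v/(1+x^2)}\leq CA$, and that $v$ is controlled in $H^s$ whenever $g_1$ is.

\emph{Step 2: gaining one derivative.}
Let $k\leq m-1$ and $F_k=v\omega g_k$. By Step 1 and Cauchy--Schwarz,
\begin{equation}
\int\frac{\abs{F_k(x)}}{1+\abs{x}}\,\dd x\leq CA^2.
\label{e5}
\end{equation}
The projection $\Pi_+$ is bounded in each $H^s(\bbR)$, and away from the diagonal it has the Cauchy kernel. So by \eqref{e5}, $\Pi_+F_k$ is controlled in $H^s$ whenever $F_k$ is. Since
\[
D(\omega g_k)=g_{k+1}+\Pi_+F_k,
\]
we arrive at the following rule for $s\geq-1$: if $g_{k+1}$ and $F_k$ are controlled in $H^s$, then $g_k$ is controlled in $H^{s+1}$.

\emph{Step 3: induction.}
By \eqref{e5} and the embedding $L^1\subset H^{-2/3}$, the rule applies with $s=-2/3$. So the functions $g_k$, $k\leq m-1$, are controlled in $H^{1/3}$, and by Step 1 so is $v$. As $H^{1/3}\subset L^4$, the $F_k$ are controlled in $L^2$. Hence $g_k$, $k\leq m-1$, and $v$ are controlled in $H^1$.

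Suppose that $1\leq l\leq m-2$ and that $v$ and $g_k$, $k\leq m-l$, are controlled in $H^l$. Since $H^l$ is an algebra, the same is true of the corresponding $F_k$. By the rule, $g_k$ is controlled in $H^{l+1}$ for $k\leq m-l-1$. This includes $g_1$, and so $v$ is controlled in $H^{l+1}$. The case $l+1=m-1$ is the claim.
\end{proof}

\subsection{End of the proof}
Put
\[
v(x)=\eta\,u(t,y+\eta x),\qquad g_k(x)=\eta^{1/2}e_k(y+\eta x).
\]
Then \eqref{e2} becomes the recursion of Lemma~\ref{lma.e3}, and $\norm{g_k}=\norm{e_k}$. By Lemma~\ref{lma.e2}, we can apply Lemma~\ref{lma.e3} with $m=j+2$ and $A=CR^{(\sigma-\gamma)m}$. Using the Sobolev inequality, we obtain
\[
\abs{\partial_x^ju(t,y)}=\eta^{-j-1}\abs{v^{(j)}(0)}\leq CR^{\gamma(j+1)+(\sigma-\gamma)mp}.
\]
The number $p$ depends only on $j$. So we can choose $\sigma$ close enough to $\gamma$ for the last exponent to be at most $\beta(j+1)$. The proof of Theorem~\ref{thm.b2} is complete. \qed

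%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems~\ref{thm.b1} and \ref{thm.b4}}\label{sec.f}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Proof of Theorem~\ref{thm.b1}(ii)}
By time translation and reflection, it suffices to consider two solutions $u$, $\widetilde u$ on $[0,t]$ with the same initial datum. Fix $\gamma\in(\alpha,1)$ and let $W$, $\widetilde W$ be the corresponding operators from Theorem~\ref{thm.b3}. The unitary operator $U=\widetilde W^*W$ maps $\calD$ onto $\calD$, and by \eqref{b1},
\[
U(xf)=xUf,\qquad UL_{u(t)}f=L_{\widetilde u(t)}Uf,\qquad f\in\calD.
\]
By the first relation, $U$ maps $(x-z)\calD$ onto itself. So by Lemma~\ref{lma.c4}(ii), each $k_z$, $\Im z>0$, is an eigenvector of $U$. No two of these vectors are orthogonal, so they all have the same eigenvalue. Their span is dense in $L^2_+$, and hence $U$ is a multiple of the identity.

The second relation now gives
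\[
\int\bigl(u(t)-\widetilde u(t)\bigr)f\overline g\,\dd x=0,\qquad f,g\in\calD.
\]
This identity does not change if $f$ and $g$ are both multiplied by $e^{iax}$, $a\in\bbR$. So it holds whenever $\widehat f,\widehat g\in C^\infty_\comp(\bbR)$, and by density for all Schwartz functions $f$, $g$. We conclude that $u(t)=\widetilde u(t)$. \qed

\subsection{Proof of Theorem~\ref{thm.b1}(i) and (iii)}
Let $u^n$ be solutions of class $\calO_\alpha$ on $\bbR$ such that $u^n(0)\to u_0$ in $\calO_\alpha$, and let $T>0$. By Theorem~\ref{thm.b2}, the functions $u^n(t)$, $\abs{t}\leq T$, lie in a bounded subset of $\calO_\alpha$. By \eqref{BO}, their time derivatives are bounded in $C^\infty(\bbR)$.

By the Arzel\`a--Ascoli theorem and the facts listed in Section~\ref{sec.b1}, every subsequence of $u^n$ has a further subsequence that converges in $C([-T,T];\calO_\alpha)$. We can pass to the limit in \eqref{BO} integrated in time, so the limit is a solution with the initial datum $u_0$. By part (ii), the limit does not depend on the subsequence. Hence the whole sequence converges.

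Applying this to the solutions with the data $\chi(x/n)u_0$, which exist by Theorem~\ref{thm.a1}, we obtain (i). Applying it to an arbitrary convergent sequence of data, we obtain (iii). \qed

\subsection{Proof of Theorem~\ref{thm.b4}}
Let $p=2$; in the Gaussian case, let $p\geq2$ be arbitrary. By stationarity and the Sobolev inequality, the random variables
\[
M_n=\sup_{n\leq x\leq n+1}\abs{u_0^{(j)}(x)}^p,\qquad n\in\mathbb Z,
\]
have the same finite expectation. So for each $\eps>0$, the series $\sum_n(1+\abs{n})^{-1-\eps}M_n$ converges almost surely, and then $u_0^{(j)}(x)=O(\abs{x}^{(1+\eps)/p})$ as $\abs{x}\to\infty$. Thus $u_0\in\calO_{1/p}$ almost surely. By Theorem~\ref{thm.b1}, the map $u_0\mapsto u(t)$ is continuous and commutes with translations. Hence it preserves stationarity and ergodicity. This proves (i).

Every $x\in\bbR$ is congruent modulo $4n$ to a point $x'\in[-2n,2n]$ with $\abs{x'}\leq\abs{x}$. So the periodic data in (ii) form a bounded sequence in $\calO_{1/2}$. They converge to $u_0$ in $C^\infty(\bbR)$, and hence in $\calO_{1/2}$. Now (ii) follows from Theorem~\ref{thm.b1}(iii). \qed

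\appendix

\section{}

\subsection{Proof of Lemma~\ref{lma.c1}}
Let $\ell=\ell(x)=\rho(x)^{-\sigma}\leq1$ and $I=[x,x+\ell]$. On $I$, the weight $\rho$ is comparable to $\rho(x)$. By Taylor's formula and the equivalence of norms on polynomials of degree less than $k$,
\[
\ell\abs{f'(x)}\leq C_k\Bigl(\frac1\ell\int_I\abs{f}^2\Bigr)^{1/2}+C_k\ell^k\sup_I\abs{f^{(k)}}.
\]
The last term is at most $C\rho(x)^{p-(\sigma-\gamma)k}$. For large $k$, this is at most $C\ell/\rho(x)$. Thus
\[
\abs{f'(x)}^2\leq\frac{C}{\ell(x)^3}\int_x^{x+\ell(x)}\abs{f}^2+\frac{C}{\rho(x)^2}.
\]
Integrating over $x$ gives the result. \qed

\subsection{Proof of Lemma~\ref{lma.c2}}
(i) Write $\eta=\Im z=R^{-\gamma}$. We claim that
\[
F(x)=-i\int_0^\infty e^{i\xi(x-\overline z)-i\zeta\xi^2/2}H(x-\zeta\xi)\,\dd\xi.
\]
Indeed, the $\xi$-derivative of the integrand is obtained by applying $i(x-\overline z-\zeta D)$ to it. So the right hand side is a polynomially bounded solution of the equation. For $\zeta\neq0$, the non-zero solutions of the homogeneous equation grow exponentially in one direction; for $\zeta=0$ there are none. This proves the claim.

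Since $\abs{\zeta}\leq2R\eta$, we have $\rho(x-\zeta\xi)\leq\rho(x)(1+2\eta\xi)$. Differentiating under the integral sign and using $\eta^{-1}\leq\rho^\gamma$, we find
\[
\abs{F^{(k)}}\leq C_k\sum_{l=0}^k\rho^{p+\gamma(k-l)}\int_0^\infty e^{-\eta\xi}\xi^l(1+2\eta\xi)^{p+k}\,\dd\xi\leq C_k\rho^{p+1+\gamma k}.
\]

(ii) Using a dyadic partition of unity, write $H=\sum_{n\geq0}H_n$, where $\rho$ is comparable to $2^n$ on the support of $H_n$ and $\abs{H_n^{(k)}}\leq C_k2^{n(p+\gamma k)}$. Fix $x_0$. By the Sobolev inequality,
\[
\abs{(e^{isD^2}H_n^{(k)})(x_0)}\leq C\norm{H_n}_{H^{k+1}}\leq C_k2^{n(p+2+\gamma k)}.
\]
So the terms with $2^n\leq C_0\rho(x_0)$ contribute at most $C_k\rho(x_0)^{p+2+\gamma k}$. If $C_0$ is large enough, then for the remaining terms $\abs{x-x_0}$ is comparable to $2^n$ on the support of $H_n$. For $s\neq0$,
\[
\abs{(e^{isD^2}H_n^{(k)})(x_0)}=\frac1{\sqrt{4\pi\abs{s}}}\Bigl|\int e^{-i(x-x_0)^2/4s}H_n^{(k)}(x)\,\dd x\Bigr|.
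\]
Integrating by parts $m\geq1$ times, we bound this by
\[
C\abs{s}^{m-1/2}\,2^{n(p+1+\gamma k-(1-\gamma)m)}.
\]
For large $m$, the sum of these bounds over $n$ is bounded uniformly in $\abs{s}\leq T$. \qed

\begin{thebibliography}{99}

\bibitem{ABFS}
L.~Abdelouhab, J.~L.~Bona, M.~Felland, J.-C.~Saut,
\emph{Nonlocal models for nonlinear, dispersive waves},
Phys. D \textbf{40} (1989), 360--392.

\bibitem{AA}
S.~Aitzhan, D.~M.~Ambrose,
\emph{Local well-posedness of the Benjamin--Ono equation with spatially quasiperiodic data},
arXiv:2412.12457.

\bibitem{BS}
C.~Berg, R.~Szwarc,
\emph{Self-adjoint operators associated with Hankel moment matrices},
J. Funct. Anal. \textbf{283} (2022), 109674.

\bibitem{BK}
T.~L.~Bock, M.~D.~Kruskal,
\emph{A two-parameter Miura transformation of the Benjamin--Ono equation},
Phys. Lett. A \textbf{74} (1979), 173--176.

\bibitem{FL}
G.~Fonseca, F.~Linares,
\emph{Benjamin--Ono equation with unbounded data},
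J. Math. Anal. Appl. \textbf{247} (2000), 426--447.

\bibitem{Ga}
C.~Gallo,
\emph{Korteweg--de Vries and Benjamin--Ono equations on Zhidkov spaces},
Adv. Differential Equations \textbf{10} (2005), 277--308.

\bibitem{GGM}
L.~Gassot, P.~G\'erard, P.~D.~Miller,
\emph{An explicit formula for the solution of the Benjamin--Ono equation and its applications},
arXiv:2610.00770.

\bibitem{Ge}
P.~G\'erard,
\emph{An explicit formula for the Benjamin--Ono equation},
Tunisian J. Math. \textbf{5} (2023), 593--603.

\bibitem{GKT}
P.~G\'erard, T.~Kappeler, P.~Topalov,
\emph{Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\mathbb T,\mathbb R)$ and qualitative properties of its solutions},
Acta Math. \textbf{231} (2023), 31--88.

\bibitem{ILS}
R.~Iorio, F.~Linares, M.~Scialom,
\emph{KdV and BO equations with bore-like data},
Differential Integral Equations \textbf{11} (1998), 895--915.

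\bibitem{Jo}
N.~J\"ockel,
\emph{Local well-posedness of the Benjamin--Ono equation for a class of bounded initial data},
arXiv:2402.01464.

\bibitem{Ka}
T.~Kato,
\emph{Integration of the equation of evolution in a Banach space},
J. Math. Soc. Japan \textbf{5} (1953), 208--234.

\bibitem{KLV}
R.~Killip, T.~Laurens, M.~Vi\c{s}an,
\emph{Sharp well-posedness for the Benjamin--Ono equation},
Invent. Math. \textbf{236} (2024), 999--1054.

\bibitem{KMV}
R.~Killip, J.~Murphy, M.~Vi\c{s}an,
\emph{Invariance of white noise for KdV on the line},
Invent. Math. \textbf{222} (2020), 203--282.

\bibitem{Me}
A.~Menikoff,
\emph{The existence of unbounded solutions of the Korteweg--de Vries equation},
Comm. Pure Appl. Math. \textbf{25} (1972), 407--432.

\bibitem{Na}
A.~Nakamura,
\emph{B\"acklund transform and conservation laws of the Benjamin--Ono equation},
J. Phys. Soc. Japan \textbf{47} (1979), 1335--1340.

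\bibitem{Pa}
H.~Papenburg,
\emph{The Benjamin--Ono equation with quasi-periodic data},
arXiv:2510.23599.

\bibitem{PT}
A.~Pushnitski, S.~Treil,
\emph{Unbounded integral Hankel operators},
arXiv preprint, February 2025.

\bibitem{Sc}
R.~Schippa,
\emph{Low-regularity well-posedness for dispersive equations with derivative nonlinearity and quasi-periodic initial data},
arXiv:2608.09470.

\bibitem{Ta}
T.~Tao,
\emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\mathbb R)$},
J. Hyperbolic Differ. Equ. \textbf{1} (2004), 27--49.

\bibitem{Wa}
Y.~Wang,
\emph{Long time well-posedness for the Benjamin--Ono equation with quasi-periodic initial data},
arXiv:2606.01778.

\bibitem{Zh}
J.~Zhao,
\emph{Local well-posedness for dispersive equations with bounded data},
arXiv:2409.04706.

\end{thebibliography}

\end{document}
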